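\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{lem*}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\eps}{\epsilon}

\title{Collective coin flipping: $\log^* n$ rounds are necessary,\\ for any message length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the full-information model, $n$ players need $\log^* n-O(1)$ rounds to flip a coin or elect a leader in the presence of a linear-size coalition, however long their messages are. This matches the protocols of Russell and Zuckerman and of Feige. More generally, we show that in every $k$-round protocol with $M$ outcomes, $O(n\log M/\log^{(k)}n)$ players can force some outcome with probability $0.99$. For long messages, a sublinear bound was previously known only for one round and two outcomes.

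The proof resembles the sampler-based analysis of AND of TRIBES circuits. If no outcome can be forced, then each outcome can be ruled out by small tribes drawn from a sampler, and a union bound rules out all outcomes at once.
\end{abstract}

\section{Introduction}

In collective coin flipping, $n$ players broadcast random messages to agree on a random bit, while a computationally unbounded coalition tries to dictate the result. The problem was posed by Ben-Or and Linial \cite{BL85}; see \cite{Dod06} for a survey. Its one-round solutions are the \emph{resilient functions} \cite{AL93,Mek17,IV24}, which are also used to build randomness extractors \cite{CZ16}.

With more rounds one can tolerate much larger coalitions. Russell and Zuckerman \cite{RZ01} and Feige \cite{Fei99} tolerate any constant fraction below $1/2$ of the players in $\log^*n+O(1)$ rounds. Determining the optimal number of rounds is a central open problem in the area \cite{CGRS25}. The known multi-round lower bounds require messages shorter than the ones these protocols use, and so even a two-round protocol had not been ruled out. We settle the problem up to an additive constant. We begin with the model.

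\begin{defn}\label{def:protocol}
A \emph{$k$-round protocol} with $n$ players and $M$ outcomes is a function $\pi:(\Sigma^n)^k\to[M]$, where $\Sigma$ is any finite alphabet. Fix a coalition $Q\subseteq[n]$. In each round the players outside $Q$ broadcast independent uniform symbols. Then the players in $Q$, who have seen everything sent so far, choose their symbols.

We say $Q$ \emph{forces $a$ with error $\gamma$} if it has a strategy under which the outcome is $a$ with probability at least $1-\gamma$.
\end{defn}

Coin flipping is the case $M=2$. In leader election the outcome is a player, and the coalition wants it to be one of its members. The definition also captures players who keep private coins and send non-uniform messages (Section \ref{sec:private}).

We write $c$ for positive absolute constants, which need not agree from one place to the next. The logarithm $\log$ is in base $2$, $\log^{(k)}$ is its $k$-th iterate, and $\log^*n$ is the least $k$ with $\log^{(k)}n\le1$.

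Our main result does not depend on the alphabet.

\begin{thm}\label{thm:main}
Let $k\ge1$, $M\ge2$, $0<\gamma\le1/2$ and $\log^{(k)}n\ge1$. In every $k$-round protocol with $n$ players and $M$ outcomes, some coalition of size at most
\[
cn\cdot\frac{\log(M/\gamma)}{\log^{(k)}n}
\]
forces some outcome with error $\gamma$.
\end{thm}

The constant is also independent of $k$, which gives the round lower bound.

\begin{thm}\label{thm:rounds}
For all $\eps,\gamma\in(0,1/2]$ there is a $k_0$ such that the following hold.
\begin{enumerate}
\item In every protocol with $M\ge2$ outcomes and at most $\log^*n-\log^*M-k_0$ rounds, some coalition of size at most $\eps n$ forces some outcome with error $\gamma$.
\item In every leader election protocol with at most $\log^*n-k_0$ rounds, some coalition of size at most $\eps n$ elects one of its members with probability at least $1-\gamma$.
\end{enumerate}
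\end{thm}

Together with \cite{RZ01,Fei99}, this shows that coin flipping and leader election against $\eps n$ players have round complexity $\log^*n\pm O(1)$, for every fixed $\eps<1/2$.

We now review the earlier lower bounds. For one round and one-bit messages, the KKL theorem \cite{KKL88} gives a coalition of size $cn/\log n$. Russell, Saks and Zuckerman \cite{RSZ02} extended this to many rounds and showed that $(1/2-o(1))\log^*n$ rounds are necessary when messages are short. Filmus, Hambardzumyan, Hatami, Hatami and Zuckerman \cite{FHHHZ19} allowed each player to send one bit with an arbitrary bias. Chattopadhyay, Gurumukhani, Ringach and Servedio \cite{CGRS25} reached $\log^*n-O(1)$ rounds, provided that messages in round $i$ have at most $(\log^{(i)}n)^{0.99}$ bits.

Long messages are harder because the coalition can no longer pick its target. For example, let each player raise a flag with probability $1/n$ and output the OR of the flags. One player can force $1$, but no small coalition can force $0$. Friedgut \cite{Fri04} conjectured that in one round $o(n)$ players can always force \emph{one} of two outcomes. Chattopadhyay and Gurumukhani \cite{CG26} recently proved this with $cn/\sqrt{\log n}$ players. Building on their proof, Friedgut \cite{Fri26} obtained $cn/(\gamma\log n)$ players for error $\gamma$.

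These results do not directly extend to three outcomes, as is explained in \cite{FHHHZ19}. After one coalition has excluded an outcome, a second coalition that chooses between the other two may steer the input to where the first one fails. Most of our work goes into the one-round case of Theorem \ref{thm:main}, which resolves this.

\begin{thm}\label{thm:one}
Let $n,M\ge2$ and $0<\gamma\le1/2$. For every $f:\Sigma^n\to[M]$, some coalition of size at most $cn\log(M/\gamma)/\log n$ forces some outcome with error $\gamma$.
\end{thm}

The table lists coalition sizes that suffice to force an outcome, for fixed $k$ and constant error.

\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
Rounds & Messages & Outcomes & Coalition size & Citation\\
\hline
$1$ & one bit & $2$ & $cn/\log n$ & \cite{KKL88}\\
\hline
$k$ & one bit & $2$ & $cn/\log^{(2k-1)}n$ & \cite{RSZ02}\\
\hline
$k$ & one biased bit & $2$ & $cn(\log^*n)^2/\log^{(4k)}n$ & \cite{FHHHZ19}\\
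\hline
$k$ & one bit & $2$ & $cn/\log^{(k)}n$ & \cite{CGRS25}\\
\hline
$1$ & any & $2$ & $cn/\sqrt{\log n}$ & \cite{CG26}\\
\hline
$1$ & any & $2$ & $cn/\log n$ & \cite{Fri26}\\
\hline
$k$ & any & $M$ & $cn\log M/\log^{(k)}n$ & Theorem \ref{thm:main}\\
\hline
\end{tabular}
\end{center}

Our bounds are close to tight for each fixed $k$, and also as a function of $M$. The protocols that show this are assembled from known parts \cite{Fei99,Mek17,IV24}.

\begin{prop}\label{prop:tight}
\begin{enumerate}
\item For every $k$ and large enough $n$ there is an explicit $k$-round coin flipping protocol in which no coalition of size $cn/(\log^{(k)}n)^2$ forces an outcome with error $1/4$.
\item For large enough $M$ and $n\ge M-1$ there is a protocol with $M$ outcomes and at most $\log^*n-\log^*M+c$ rounds in which no coalition of size $n/4$ forces an outcome with error $1/10$. If $M=n+1$, one round suffices.
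\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}

Our proof resembles the analysis by Ivanov and Viola \cite{IV24} of AND of TRIBES circuits over biased bits, a construction that goes back to Ajtai and Linial \cite{AL93}. Their tribes come from a generator with two properties. It is a \emph{sampler}, so a fixed coalition does little damage to a random tribe. It is also a \emph{design}, so two tribes have limited overlap. Each subcircuit is very likely to be set to $1$ by tribes that the coalition does not touch, and a union bound handles the AND.

A similar pattern appears in a circuit extracted from the protocol. Suppose that no small coalition forces an outcome of $f:\Sigma^n\to[M]$. For each outcome $a$, the event that $a$ is ruled out plays the part of a subcircuit. We show that it has small tribes, that these can be drawn from a sampler, and that independent draws form a design. The union bound then gives an input that rules out every outcome, which is absurd. Our sampler comes from the minimax theorem, and we do not need the expander walks or Janson's inequality of \cite{IV24}.

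\paragraph*{Small tribes}
The tribes come from a lopsided form of Friedgut's conjecture: if a large coalition cannot force one value, then a tiny coalition forces the other.

\begin{lem}\label{lem:tribes}
Let $F:\Sigma^n\to\zo$, $0<\eps\le1/4$ and $0<\delta\le1/2$. Either a coalition of size at most $4\eps n$ forces $0$ with error $\delta$, or a coalition of size at most $\delta^{-35/\eps}$ forces $1$ with error $\delta$.
\end{lem}

A dichotomy of this kind is implicit in \cite{CG26}, for constant $\delta$ and with size $\exp(O(1/\eps^2))$, through a theorem of Hatami \cite{Hat12}. We will take $\delta$ below $1/M$, so the dependence on $\delta$ matters here.

For the next two definitions fix $f:\Sigma^n\to[M]$, $\eps$ and $\delta$, and set $h:=\lfloor\delta^{-35/\eps}\rfloor$.

\begin{defn}\label{def:tribe}
Let $a\in[M]$ and $J,H\subseteq[n]$. We say $J$ is a \emph{tribe for $a$ against $H$} if $|J|\le h$, $J\cap H=\emptyset$, and with probability at least $1-\delta$ over a uniform $x\in\Sigma^{[n]\setminus(J\cup H)}$,
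\[
\exists z\in\Sigma^J\ \ \forall w\in\Sigma^H:\quad f(x,z,w)\ne a.
\]
\end{defn}

Note that $H$ moves last. A tribe against $H$ is also a tribe against every $H'\subseteq H$, because the random symbols in $H\setminus H'$ are just one choice for that part of $w$.

\paragraph*{The sampler property}
Lemma \ref{lem:tribes} gives a tribe against each $H$, but the tribe depends on $H$. We want the tribes of different outcomes to work against each other, so we must choose them without knowing $H$.

\begin{defn}\label{def:sampler}
A distribution $D$ over subsets of $[n]$ of size at most $h$ is a \emph{sampler for $a$} if for every $H$ with $|H|\le Mh$,
\[
\P_{J\sim D}[J\text{ is a tribe for $a$ against }H]\ge1-\frac1{2M}.
\]
\end{defn}

\begin{lem}\label{lem:sampler}
Let $M\ge2$, $0<\eps\le1/4$, $0<\delta\le1/2$, and suppose $3M^2h^2\ln(n+1)\le\eps n$. If no coalition of size at most $5\eps n$ forces $a$ with error $\delta$, then there is a sampler for $a$.
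\end{lem}

\paragraph*{The design and the union bound}
We can now finish the one-round case.

\begin{proof}[Proof of Theorem \ref{thm:one}]
Set $\delta:=\gamma/M\le1/4$ and $\eps:=350\ln(1/\delta)/\ln n$. We show that a coalition of size at most $5\eps n$ suffices. If $5\eps\ge1$, take all the players. Otherwise $n>\delta^{-1750}$, so $n\ge4^{1750}$ and $M\le n^{0.001}$. Also $h\le n^{0.1}$ and $\eps\ge1/\ln n$. Hence $3M^2h^2\ln(n+1)\le\eps n$.

Suppose no coalition of size at most $5\eps n$ forces an outcome with error $\delta$. By Lemma \ref{lem:sampler} every $a\in[M]$ has a sampler $D_a$. Draw $J_a\sim D_a$ independently and let $H_a:=\bigcup_{b\ne a}J_b$. The set $H_a$ is independent of $J_a$ and has size at most $Mh$. So with probability at least $1/2$, each $J_a$ is a tribe for $a$ against $H_a$. Fix such a choice. The $J_a$ are then pairwise disjoint, and $J_a\cup H_a$ is the same set $U$ for all $a$.

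Pick $x\in\Sigma^{[n]\setminus U}$ uniformly. With probability at least $1-M\delta>0$, for every $a$ there is a $z_a\in\Sigma^{J_a}$ that makes $f\ne a$ whatever is written on the other tribes. Then $f(x,z_1,\dots,z_M)$ is different from every $a\in[M]$, a contradiction.
\end{proof}

\paragraph*{Adding a round}
Each further round costs one exponential in the number of players.

\begin{lem}\label{lem:round}
There is a constant $m_0$ such that the following holds for $m\ge m_0$, $M\le2^m$ and $\eps\le1$. Suppose that in every $k$-round protocol with $m$ players and $M$ outcomes, a coalition of size at most $\eps m$ forces some outcome with error $\gamma$. Then in every $(k+1)$-round protocol with $n\ge2^{m^3}$ players and $M$ outcomes, a coalition of size at most $(\eps+1/m)n$ forces some outcome with error $\gamma+1/m$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c_1$ be the constant in Theorem \ref{thm:one} and let $c_2$ be a large enough constant. Set $t:=\log(M/\gamma)\ge2$ and $\eps:=c_2t/\log^{(k)}n$. We find a coalition of size at most $\eps n$, so we may assume $\eps<1$. Define
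\[
n_1:=\big\lfloor(\log^{(k-1)}n)^{1/4}\big\rfloor,\qquad n_{j+1}:=2^{n_j^3}.
\]
Since $\log^{(k-1)}n=2^{c_2t/\eps}$, we have $\log n_1\ge c_2t/(5\eps)$. In particular $n_1\ge\max\{m_0,M,4/\eps,4/\gamma\}$. As $n_{j+1}^4\le2^{n_j^4}$, induction gives $n_j^4\le\log^{(k-j)}n$ for $j\le k$. Thus $n_k\le n$.

By Theorem \ref{thm:one}, in a one-round protocol with at least $n_1$ players, a fraction at most $c_1(t+1)/\log n_1\le\eps/2$ of the players forces an outcome with error $\gamma/2$. Apply Lemma \ref{lem:round} with $m=n_1,\dots,n_{k-1}$ in turn. We reach all $k$-round protocols with at least $n_k$ players. The fraction and the error each grow by at most $\sum_j1/n_j\le2/n_1\le\min\{\eps,\gamma\}/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rounds}]
Let $T:=c\log(M/\gamma)/\eps+1$ with $c$ from Theorem \ref{thm:main}. If $k<\log^*n-\log^*T$ then $\log^{(k)}n>T$, and that theorem gives a coalition of size at most $\eps n$. The first item follows since $\log^*T-\log^*M$ is bounded above in terms of $\eps$ and $\gamma$.

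For the second item we may assume $n\ge4/\eps$. Split the players into $M=\lceil4/\eps\rceil$ groups of size at most $\eps n/2$, and let the outcome be the group of the leader. By the first item, $\eps n/2$ players can force a group. Add that group to the coalition, and let the added players behave honestly.
\end{proof}

\subsection{Future Directions}

For fixed $k$, Theorem \ref{thm:main} and Proposition \ref{prop:tight} differ by a factor of $\log^{(k)}n$. By Lemma \ref{lem:round} this is a question about one round. A bound of $O(n/\log^\alpha n)$ for one round, two outcomes and all alphabets would give $O(n/(\log^{(k)}n)^\alpha)$ for every fixed $k$.

We also ask for the largest $M$ such that $\eps n$ players can force an outcome of every $f:\Sigma^n\to[M]$ with small constant error. For small fixed $\eps$ we show that it lies between $n^{c\eps}$ and $n$. Does the exponent tend to $0$ with $\eps$?

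\subsection{Organization}

Sections \ref{sec:tribes}, \ref{sec:sampler} and \ref{sec:round} contain the proofs of Lemmas \ref{lem:tribes}, \ref{lem:sampler} and \ref{lem:round}. Section \ref{sec:tight} gives the protocols of Proposition \ref{prop:tight}. Proofs of a few known facts are collected in Section \ref{sec:deferred}.

\section{Resilience to small tribes}\label{sec:tribes}

The goal of this section is Lemma \ref{lem:tribes}, which we recall.

\begin{lem*}
Let $F:\Sigma^n\to\zo$, $0<\eps\le1/4$ and $0<\delta\le1/2$. Either a coalition of size at most $4\eps n$ forces $0$ with error $\delta$, or a coalition of size at most $\delta^{-35/\eps}$ forces $1$ with error $\delta$.
\end{lem*}

The proof combines three known ideas. As in \cite{Fri26}, we add an atom to the distribution of a symbol and choose its mass so that the total influence is small. As in \cite{CG26}, we write each symbol as a maximum over biased bits. We then apply the sharp form, due to Keevash, Lifshitz, Long and Minzer \cite{KLLM24}, of Bourgain's booster theorem \cite{Bou99}. We choose the mass and the tribe together, by maximizing one potential, and this makes the size polynomial in $1/\delta$.

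First, a standard shifting argument \cite{BL85,BKKKL92,CG26} reduces to monotone functions.

\begin{fact}\label{fact:monotone}
For every $F:[r]^n\to\zo$ there is a monotone $G:[r]^n\to\zo$ such that whenever a coalition forces a value of $G$ with error $\delta$, it forces the same value of $F$ with error $\delta$.
\end{fact}

Next, let $y_1,\dots,y_N$ be independent bits with $\P[y_j=1]=p_j\in(0,1/2]$, and let $v_j:=p_j(1-p_j)$. We write $g_{S\to b}$ for $g$ with the inputs in $S$ set to $b$, and $D_jg:=g_{j\to1}-g_{j\to0}$. The \emph{total influence} of a monotone Boolean function $g$ is $I(g):=\sum_jv_j\E[D_jg]$.

\begin{prop}\label{prop:booster}
Let $K\ge1$ and let $g:\zo^N\to\zo$ be monotone and not constant, with $I(g)\le K\Var(g)$. Then there is a set $S$ with $\E[g_{S\to1}]>\E[g]+2^{-16K}|S|$.
\end{prop}

This is a version of the theorem of \cite{KLLM24}. We need it for unequal biases and small variance, so we repeat their argument in Section \ref{sec:booster}.

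\subsection{Proof of Lemma \ref{lem:tribes}}

Duplicating all symbols equally often does not change what a coalition can force. So we may assume $\Sigma=[r]$ with $r\ge2/\eps$, and by Fact \ref{fact:monotone} that $F$ is monotone. Suppose both alternatives fail. Set
\[
L:=\ln(2/\delta^2),\qquad K:=L/\eps,\qquad\kappa:=2^{-16K},\qquad h_0:=(L+1)/\kappa.
\]
We have $L\le3\ln(1/\delta)$, so $L+1\le\delta^{-3}\le\delta^{-1/\eps}$ and $1/\kappa\le\delta^{-34/\eps}$. Hence $h_0\le\delta^{-35/\eps}$.

\paragraph*{Choosing the measure and the tribe}
Add a symbol $0$, which $F$ reads as $1$. Let $\nu_s$ be the distribution that gives $0$ with probability $s$ and otherwise a uniform element of $[r]$. Define
\[
\phi_J(s):=\E_{x\sim\nu_s^n}[F_{J\to r}(x)].
\]
This is a polynomial in $s$. By monotonicity it is nonincreasing in $s\in[0,1]$ and nondecreasing in $J$.

Under $\nu_{2\eps}^n$, the set of zeros has size at most $4\eps n$ with probability at least $1/2$, by Markov's inequality. No set of that size forces $0$ with error $\delta$, so $\phi_\emptyset(2\eps)\ge\delta/2$. No set of size at most $h_0$ forces $1$ with error $\delta$, so $\phi_J(0)<1-\delta$ for $|J|\le h_0$. Therefore
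\begin{equation}\label{eq:range}
\delta/2\le\phi_J(s)<1-\delta\qquad\text{for all }|J|\le h_0\text{ and }s\in[\eps,2\eps].
\end{equation}
Let $\lambda(q):=\ln(q/(1-q))$. Among the pairs in \eqref{eq:range}, choose $(J,s)$ to maximize
\[
\Psi(J,s):=\lambda(\phi_J(s))-K(2\eps-s)-\kappa|J|.
\]
We have $\Psi(J,s)\ge\Psi(\emptyset,2\eps)>\ln(\delta/2)$ and $\lambda(\phi_J(s))<\ln(1/\delta)$. Thus $K(2\eps-s)+\kappa|J|<L$, which gives $s>\eps$ and $|J|<L/\kappa$.

Since $s$ can be decreased, $\partial\Psi/\partial s\ge0$ at the maximum. That is,
\begin{equation}\label{eq:derivative}
-\phi_J'(s)\le K\phi_J(s)(1-\phi_J(s)).
\end{equation}
Moreover, for every $R\subseteq[n]$,
\begin{equation}\label{eq:noboost}
\phi_{J\cup R}(s)\le\phi_J(s)+\kappa|R|.
\end{equation}
This is trivial if $|R|>1/\kappa$. Otherwise $|J\cup R|\le h_0$, and it follows from maximality and $\lambda'\ge1$.

\paragraph*{Passing to biased bits}
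For $i\notin J$ and $a\in[r]$ take independent bits $y_{i,a}$, equal to $1$ with probability
\[
p_a:=\frac{\nu_s(a)}{\nu_s(\{0,\dots,a\})}\le\frac1{rs}\le\frac12.
\]
Let $x_i$ be the largest $a$ with $y_{i,a}=1$, or $0$ if there is none. The product $\P[x_i\le a]=\prod_{b>a}(1-p_b)$ telescopes to $\nu_s(\{0,\dots,a\})$, so $x_i\sim\nu_s$. Define $g(y):=F_{J\to r}(x)$. It is monotone, its mean is $\phi_J(s)$, and by \eqref{eq:range} it is not constant.

\begin{claim}\label{claim:influence}
$I(g)\le-\phi_J'(s)$.
\end{claim}

\begin{proof}
Differentiating the product measure gives
\[
-\phi_J'(s)=\sum_{i\notin J}\E\Big[\frac1r\sum_{a\in[r]}F_{J\to r,\,i\to a}(x)-F_{J\to r,\,i\to0}(x)\Big].
\]
Fix $i\notin J$ and the bits of all other players. If the resulting function of $x_i$ is constant, it contributes $0$ to both sides of the claim. Otherwise it is the indicator of $x_i\ge\tau$ for some $\tau\in[r]$, and so it is the OR of the bits $y_{i,a}$ with $a\ge\tau$. Let $u:=\prod_{a\ge\tau}(1-p_a)=\P[x_i<\tau]$. The contribution to $-\phi_J'(s)$ is $(r-\tau+1)/r\ge1-u$. The contribution to $I(g)$ is
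\[
\sum_{a\ge\tau}p_a(1-p_a)\prod_{b\ge\tau,\,b\ne a}(1-p_b)=u\sum_{a\ge\tau}p_a\le u\ln(1/u)\le1-u.\qedhere
\]
\end{proof}

By Claim \ref{claim:influence} and \eqref{eq:derivative}, $I(g)\le K\Var(g)$. So Proposition \ref{prop:booster} gives a set $S$ of bits with $\E[g_{S\to1}]>\phi_J(s)+\kappa|S|$. Let $R$ be the set of players who own a bit in $S$. Then $|R|\le|S|$, and $\phi_{J\cup R}(s)\ge\E[g_{S\to1}]$ by monotonicity. This contradicts \eqref{eq:noboost}.\hfill$\qed$

\subsection{Proof of Proposition \ref{prop:booster}}\label{sec:booster}

Let $\xi_j:=y_j-p_j$. For a set $S$, write $\xi_S$, $v_S$ and $D_S$ for the products of $\xi_j$, $v_j$ and $D_j$ over $j\in S$. Every function on $\zo^N$ has an orthogonal expansion $f=\sum_Tf_T\xi_T$. The noise operator is $N_\rho f:=\sum_T\rho^{|T|}f_T\xi_T$. From the expansion,
\begin{equation}\label{eq:parseval}
v_S\|D_Sf\|_2^2=\sum_{T\supseteq S}v_Tf_T^2,\qquad D_SN_\rho f=\rho^{|S|}N_\rho D_Sf.
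\end{equation}
In particular $I(g)=\sum_T|T|v_Tg_T^2$, since $D_jg$ takes values in $\zo$. We use the following hypercontractive inequality of the type introduced in \cite{KLLM24}. A proof is in Section \ref{sec:deferred}.

\begin{fact}\label{fact:hyper}
$\|N_{1/2}f\|_4^4\le\sum_Sv_S\|D_Sf\|_2^4$.
\end{fact}

Let $\kappa:=2^{-16K}$ and suppose $\E[g_{S\to1}]\le\E[g]+\kappa|S|$ for all $S$. We first bound the derivatives of $g$. Let $S\ne\emptyset$. Then $D_Sg$ is a signed sum of $2^{|S|}$ restrictions of $g$, with signs adding to $0$. Each restriction lies between $g_{S\to0}$ and $g_{S\to1}$, so $|D_Sg|\le2^{|S|}(g_{S\to1}-g_{S\to0})$. The bits in $S$ are all $0$ with probability at least $2^{-|S|}$, so $\E[g_{S\to1}-g_{S\to0}]\le2^{|S|}\E[g_{S\to1}-g]$. Together,
\begin{equation}\label{eq:global}
\|D_Sg\|_2^2\le8^{|S|}\kappa|S|\le16^{|S|}\kappa.
\end{equation}

Fix $j$, and let $d:=D_jg$ and $f:=N_{1/4}d$. If $j\in S$ then $D_Sf=0$. Otherwise \eqref{eq:parseval} and \eqref{eq:global} give $\|D_Sf\|_2^2\le16^{-|S|}\|D_{S\cup\{j\}}g\|_2^2\le16\kappa$. Also by \eqref{eq:parseval},
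\[
\sum_Sv_S\|D_Sf\|_2^2=\sum_T(2/16)^{|T|}v_Td_T^2\le\E[d^2]=\E[d].
\]
Fact \ref{fact:hyper} now gives $\|N_{1/8}d\|_4^4\le16\kappa\E[d]$. By H\"older's inequality,
\[
\E[d\cdot N_{1/8}d]\le\E[d]^{3/4}\big(16\kappa\E[d]\big)^{1/4}=2\cdot16^{-K}\E[d].
\]
Multiply by $v_j$ and sum over $j$ to get
\[
\sum_{T\ne\emptyset}|T|\,8^{1-|T|}v_Tg_T^2\le2\cdot16^{-K}I(g)\le2K\cdot16^{-K}\Var(g).
\]
The weights $v_Tg_T^2/\Var(g)$ form a distribution over nonempty sets, under which $|T|$ has mean at most $K$. By Jensen's inequality the left side is at least $8^{1-K}\Var(g)$. Hence $2^{K+2}\le K$, which is false.\hfill$\qed$

\section{Tribes to samplers}\label{sec:sampler}

We turn to Lemma \ref{lem:sampler}. The proof is a sampling argument for zero-sum games, in the style of Lipton and Young \cite{LY94}. It works because a tribe is much smaller than the sets it can withstand.

\begin{lem*}
Let $M\ge2$, $0<\eps\le1/4$, $0<\delta\le1/2$, and suppose $3M^2h^2\ln(n+1)\le\eps n$. If no coalition of size at most $5\eps n$ forces $a$ with error $\delta$, then there is a sampler for $a$.
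\end{lem*}

\begin{claim}\label{claim:tribe}
Under these hypotheses there is a tribe for $a$ against every $H$ with $|H|\le\eps n$.
\end{claim}

\begin{proof}
Define $F:\Sigma^{[n]\setminus H}\to\zo$ by $F(x)=1$ if and only if $f(x,w)\ne a$ for all $w\in\Sigma^H$. If $Q$ forces $F$ to $0$ with error $\delta$, then $Q\cup H$ forces $f$ to $a$ with error $\delta$. So no $Q$ of size at most $4\eps n$ does this. By Lemma \ref{lem:tribes}, some $J\subseteq[n]\setminus H$ with $|J|\le h$ forces $F$ to $1$ with error $\delta$. This is exactly the condition in Definition \ref{def:tribe}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sampler}]
Consider the finite zero-sum game in which one side picks $J$ with $|J|\le h$, the other picks $H$ with $|H|\le Mh$, and the first side wins if $J$ is a tribe for $a$ against $H$. A sampler is a mixed strategy that wins with probability at least $1-1/(2M)$. Suppose there is none. By the minimax theorem there is a distribution over $H$ against which every $J$ wins with probability less than $1-1/(2M)$.

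Draw $H_1,\dots,H_\ell$ independently from this distribution, where $\ell:=\lceil2Mh\ln(n+1)\rceil$. A fixed $J$ wins against all of them with probability less than $e^{-\ell/(2M)}\le(n+1)^{-h}$. There are at most $(n+1)^h$ choices of $J$. So we can fix $H_1,\dots,H_\ell$ such that no $J$ wins against all of them.

However, their union has size at most $\ell Mh\le3M^2h^2\ln(n+1)\le\eps n$. By Claim \ref{claim:tribe} there is a tribe for $a$ against the union, and it is a tribe against each $H_i$. This is a contradiction.
\end{proof}

\section{One round to many rounds}\label{sec:round}

We now prove Lemma \ref{lem:round}. As in \cite{RSZ02,FHHHZ19}, we label each first-round transcript with a coalition that wins from there, and we force the label. The hypothesis holds for all alphabets, so we can treat a whole group as one player. This keeps the number of labels independent of $n$.

\begin{proof}[Proof of Lemma \ref{lem:round}]
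Let $\pi$ be a $(k+1)$-round protocol with $n\ge2^{m^3}$ players. Split the players into $m$ groups of size at most $\lceil n/m\rceil$. For $x\in\Sigma^n$, let $\pi_x$ be the protocol that remains after the first round has produced $x$. View $\pi_x$ as a $k$-round protocol whose $m$ players are the groups. Its alphabet is $\Sigma^{\lceil n/m\rceil}$, and the surplus symbols of smaller groups are ignored. By hypothesis, some set $R_x$ of at most $\eps m$ groups forces some outcome $a_x$ of $\pi_x$ with error $\gamma$.

The function $x\mapsto(R_x,a_x)$ takes at most $2^mM\le4^m$ values. By Theorem \ref{thm:one}, some coalition $Q_0$ forces one of its values $(R,a)$ with error $1/m$, where
\[
|Q_0|\le cn\cdot\frac{\log(m4^m)}{m^3}\le\frac{cn}{m^2}.
\]
Let $Q$ consist of $Q_0$ and the players of the groups in $R$. For $m_0$ large enough,
\[
|Q|\le cn/m^2+\eps m\lceil n/m\rceil\le cn/m^2+\eps n+m\le(\eps+1/m)n.
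\]

In the first round $Q_0$ follows its strategy and the rest of $Q$ sends uniform symbols. Except with probability $1/m$, the resulting $x$ has $(R_x,a_x)=(R,a)$. In the later rounds the groups in $R$ follow their strategy for $\pi_x$, and the rest of $Q$ sends uniform symbols. The outcome is $a$ except with probability $\gamma+1/m$.
\end{proof}

\section{Matching protocols}\label{sec:tight}

Here we prove Proposition \ref{prop:tight}. Both protocols start with Feige's lightest-bin rule \cite{Fei99}.

\begin{fact}\label{fact:bin}
For large $N$, one round suffices for $N$ players to select a committee of exactly $\lceil\log^4N\rceil$ of them with the following guarantee. If the coalition has at most an $\alpha\le1/2$ fraction of the players, then except with probability $1/N$ it has at most an $\alpha+2/\log N$ fraction of the committee.
\end{fact}

For the first item, apply Fact \ref{fact:bin} $k-1$ times. The last committee has $N$ members, where $\log N=\Theta(\log^{(k)}n)$. With probability $1-o(1)$, the fraction of bad players has grown by only $o(1/\log^2N)$. In round $k$ each member sends a bit and we apply a resilient function. By \cite{Mek17,IV24} there is an explicit $C:\zo^N\to\zo$ with $|\E[C]-1/2|\le1/10$ such that, for every $Q$, uniform bits outside $Q$ leave $C$ undetermined with probability at most $c|Q|\log^2N/N$. If the initial fraction is a small enough multiple of $1/(\log^{(k)}n)^2$, this probability is at most $1/10$. So each outcome has probability at most $0.7+o(1)<3/4$.

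For the second item, apply Fact \ref{fact:bin} until the committee has $m<M$ members. This takes at most $\log^*n-\log^*M+c$ rounds, and none if $M=n+1$. Every application has $N\ge M$, and the sizes drop rapidly. So for large $M$ the terms $2/\log N$ sum to at most $1/4$, and the failure probabilities sum to at most $1/10$. Barring a failure, at least half of the committee is honest.

In one more round each member names a uniform element of $[m+1]$, and the outcome is the least element that nobody named. A fixed element escapes $m/2$ honest members with probability at most $(1-1/(m+1))^{m/2}\le2^{-1/2}$. So each outcome has probability at most $0.1+2^{-1/2}<0.9$.\hfill$\qed$

\section{Deferred proofs}\label{sec:deferred}

\subsection{Proof of Fact \ref{fact:monotone}}

For $i=1,\dots,n$ in turn, sort the values on every line in direction $i$ into nondecreasing order. Two lines that are pointwise ordered remain so after sorting. Thus monotonicity in earlier directions is kept, and the final function is monotone.

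It remains to check that one sorting step does not help a coalition $Q$ to force a value $b$. If $i\in Q$ nothing changes, because each line takes the same set of values as before. If $i\notin Q$, fix the coordinates outside $Q\cup\{i\}$. For $z\in[r]^Q$, let $A_z$ be the set of values of $x_i$ that give output $b$. Before sorting, $Q$ succeeds with probability $|\bigcup_zA_z|/r$. After sorting the sets have the same sizes and are nested, so $Q$ succeeds with probability $\max_z|A_z|/r$, which is no larger.

\subsection{Proof of Fact \ref{fact:hyper}}

We prove the inequality for $f$ with values in any Euclidean space, in the form
\[
\E|N_{1/2}f|^4\le\sum_Sv_S\big(\E|D_Sf|^2\big)^2,
\]
by induction on the number of bits. With no bits the two sides are equal.

Let $\xi,v$ belong to the last bit $y_N$, and write $f=a+\xi b$ where $a$ and $b=D_Nf$ do not depend on $y_N$. Let $A:=N_{1/2}a$ and $B:=N_{1/2}b$. Then
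\[
|N_{1/2}f|^2=|A|^2+\xi\langle A,B\rangle+\xi^2|B|^2/4.
\]
Square this and average over $y_N$. We have $\E[\xi]=0$ and $\E[\xi^2]=v$, and $|\E[\xi^3]|,\E[\xi^4]\le v$. So the average is at most
\[
|A|^4+\tfrac32v|A|^2|B|^2+\tfrac12v|A||B|^3+\tfrac1{16}v|B|^4\le\big(|A|^2+v|B|^2\big)^2+v|B|^4,
\]
using $2|A||B|^3\le|A|^2|B|^2+|B|^4$.

Apply the induction hypothesis to the pair $(a,\sqrt v\,b)$ for the first term and to $b$ for the second. For $S\not\ni N$ we have $\E|D_S(a,\sqrt v\,b)|^2=\E|D_Sf|^2$ and $D_Sb=D_{S\cup\{N\}}f$. So the first term yields the sets without $N$, and the second yields the sets with $N$.

\subsection{Proof of Fact \ref{fact:bin}}

Let $m:=\lceil\log^4N\rceil$. Each player names one of $B:=\lceil N/m\rceil$ bins uniformly. The bin with the fewest players has at most $m$ of them, and we pad it to exactly $m$ by a fixed rule. The expected number of honest players in a bin is $\mu\ge(1-\alpha)(1-m/N)m\ge m/3$. By the Chernoff bound, every bin gets at least $(1-1/\log N)\mu$ honest players, except with probability $N\exp(-\log^2N/6)\le1/N$. Finally, $(1-1/\log N)\mu\ge(1-\alpha-2/\log N)m$.

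\subsection{Private coins and non-uniform messages}\label{sec:private}

Suppose each player tosses finitely many private coins, and computes each message from these coins and the transcript of the earlier rounds. Conditioning on a transcript restricts the coins of each honest player separately. So in the next round the honest messages are independent, with rational probabilities determined by the transcript.

Let $|\Sigma|$ be a common denominator of all these probabilities. For each transcript and player, fix a map that turns a uniform symbol into a message with the right distribution. This defines a protocol as in Definition \ref{def:protocol} with the same number of rounds. A coalition can run any attack on it against the original protocol. It replaces each honest message with a uniformly random preimage, and it sends the images of the symbols that the attack chooses. The distribution of the outcome is the same.

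\end{document}
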